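\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gate}{\mathrm{Gate}}

\title{Luby's Algorithm Takes About $\log^{3/2}\Delta$ Rounds at Its Slowest Node}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Luby's algorithm computes a maximal independent set in synchronous rounds. In each round every undecided vertex draws a fresh random priority, and the local minima join the set.
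In a graph of maximum degree $\Delta$, a uniformly random vertex is decided after $O(\log\Delta)$ rounds in expectation.
For a worst-case vertex, the best known bound is $O(\log^2\Delta)$, due to Barenboim, Elkin, Pettie, and Schneider (JACM~'16) and Ghaffari (SODA~'16). Ghaffari achieved $O(\log\Delta)$ with a different algorithm.
We show that the correct exponent for Luby's algorithm is $3/2$.
\emph{Every} vertex of every graph is decided within $O(\log^{3/2}\Delta+\log(1/\eps))$ rounds with probability $1-\eps$. Conversely, there are graphs in which a given vertex remains undecided for $\Omega(\log^{3/2}\Delta/(\log\log\Delta)^2)$ rounds with probability at least $1/2$.
\end{abstract}

\section{Introduction}

A set of vertices of a graph $G=(V,E)$ is a \emph{maximal independent set} (MIS) if it spans no edge and every other vertex has a neighbor in it. Forty years ago, Luby~\cite{Luby} and Alon, Babai, and Itai~\cite{ABI} showed that an MIS can be found in $O(\log |V|)$ randomized parallel rounds. The most familiar form of Luby's algorithm repeats two steps:
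\begin{itemize}
\item Every undecided vertex draws a fresh priority uniformly from $[0,1]$.
\item Every undecided vertex whose priority is below those of all its undecided neighbors joins the MIS. These vertices and their neighbors become \emph{decided}.
\end{itemize}

The classical analysis is global: in expectation, each round removes at least half of the remaining edges~\cite{MRSZ}. If the maximum degree is $\Delta$, it follows that a \emph{uniformly random} vertex is decided within $O(\log\Delta+\log(1/\eps))$ rounds with probability $1-\eps$. This gives no such guarantee to a particular vertex. A vertex whose neighbors all have much larger degree is unlikely to be decided in the current round, and the same may hold for those neighbors.

Ghaffari~\cite{Gha16} called the number of rounds needed by a worst-case vertex the \emph{local complexity} of an algorithm. The degree-reduction argument of Barenboim, Elkin, Pettie, and Schneider~\cite{BEPS} bounds the local complexity of Luby's algorithm by
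\[
O\bigl(\log^2\Delta+\log\Delta\cdot\log(1/\eps)\bigr);
\]
see~\cite{Gha16}. Ghaffari then designed a new algorithm, in which vertices adjust their marking probabilities over time, with local complexity $O(\log\Delta+\log(1/\eps))$. This leaves open whether the change of algorithm was needed. To our knowledge, the dependence $\log^2\Delta$ has not been improved for Luby's algorithm, and no graph was known in which a vertex waits for $\omega(\log\Delta)$ rounds.
\begin{center}
\emph{How many rounds does Luby's algorithm need at a worst-case vertex?}
\end{center}

\subsection{Our result}

We answer this question up to a factor of $(\log\log\Delta)^2$.

\begin{theorem}\label{thm:upper}
Let $G$ be a graph of maximum degree at most $\Delta$, where $\Delta\ge2$. Let $v$ be any vertex and let $0<\eps<1$. With probability at least $1-\eps$, Luby's algorithm decides $v$ within
\[
O\bigl(\log^{3/2}\Delta+\log(1/\eps)\bigr)
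\]
rounds.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every sufficiently large $\Delta$ there are a graph of maximum degree at most $\Delta$ and a vertex $v$ in it such that, with probability at least $1/2$, Luby's algorithm leaves $v$ undecided for
\[
\Omega\Bigl(\frac{\log^{3/2}\Delta}{(\log\log\Delta)^2}\Bigr)
\]
rounds.
\end{theorem}

Thus Luby's algorithm does not match Ghaffari's bound, and its worst-case vertex is slower than its average vertex by a factor of roughly $\sqrt{\log\Delta}$. We do not determine the power of $\log\log\Delta$.

The proof of Theorem~\ref{thm:upper} uses the algorithm only through Lemma~\ref{lem:good}. It therefore also applies, with other constants, to the variant that marks a vertex of degree $d$ with probability $1/(2d)$. We prove Theorem~\ref{thm:lower} only for random priorities.

\subsection{Other related work}

The closest work in method is that of Dalirrooyfard, Makarychev, Mitrovi\'c, and Ramachandran~\cite{DMMR}. They study the recursive simulation of the randomized greedy MIS, which draws its priorities only once. Yoshida, Yamamoto, and Ito~\cite{YYI} had bounded the cost of this recursion from an average vertex, and \cite{DMMR} gives a $\mathrm{poly}(\Delta)$ bound from every vertex of a tree. The same greedy process has parallel depth $O(\log|V|)$ with high probability~\cite{FN}, improving on~\cite{BFS}, and its query depth obeys the same bound~\cite{MS}. In that process the vertices of early rank thin out the graph at a fixed rate. Luby's algorithm has no such common schedule.

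Lower bounds that hold for all distributed MIS algorithms appear in~\cite{KMW,KS}, and for node-averaged complexity in~\cite{BGKO}. In view of~\cite{Gha16}, no such bound can give local complexity $\omega(\log\Delta)$ for constant $\eps$. Theorem~\ref{thm:lower} therefore has to use the specific dynamics of Luby's algorithm.

\subsection{Overview of our approach}

Our upper bound follows the plan of~\cite{DMMR}. That paper cuts the ranks into dyadic intervals and counts \emph{candidate paths}, which record only the interval of each vertex. The number of options at a step of such a path is controlled by a ratio of scales, except at steps with unusually large branching. Large branching tends to eliminate the vertex at which it occurs, so these steps can be paid for with an exponential tail bound. We carry out this plan with degrees in place of ranks. The lemmas of~\cite{DMMR} rely on the independence of disjoint subtrees, and we do not use them.

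Consider first a graph in which all degrees are below $2^p$. How long can a vertex keep degree at least $2^{p-h}$? In each round, either it is removed with constant probability, or most of its neighbors lie at a higher dyadic scale of degree. Its survival is thus explained by paths that climb the scales and reach vertices that were lucky. Such a path has at most $h$ steps. Each step has at most $2^p$ options, of which about $2^{p-h}$ or more must be usable, so the effective number of paths is $2^{O(h^2)}$. Luck costs a constant factor per round. Hence $O(h^2)$ rounds suffice.

One would like to repeat this argument, lowering the cap $2^p$ each time. There are two obstacles. First, a few lucky vertices always stay above the cap, and a path through one of them may have $\Delta$ options. Second, the paths that are still present are not a fair sample, because the process may have removed exactly those that avoid lucky vertices.

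\paragraph{Candidate weights and the first obstacle (Section~\ref{sec:upper}).}
We do not try to maintain a cap on the degrees. We maintain a bound of $\mathrm{poly}(\Delta)$ on the total weight of the candidate paths from each vertex, for each range of scales whose natural branching is at most $\mathrm{poly}(\Delta)$. Lowering the cap by $\sqrt{\log\Delta}$ scales raises these bounds only to a constant power. Then $O(\log\Delta)$ rounds remove almost all of the weight on vertices above the cap, which restores the bounds.

\paragraph{Bounded weights and the second obstacle (Section~\ref{sec:decay}).}
We define the weights so that no single vertex carries more than $\mathrm{poly}(\Delta)$. A large total weight is then spread over many independent parts of the graph, and it decays with overwhelming probability. The failure probability is small enough for a union bound over all nearby vertices, so selection among them cannot help.

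\paragraph{Exploiting both obstacles (Sections~\ref{sec:lower} and~\ref{sec:store}).}
A \emph{ladder} of cliques of increasing size keeps its bottom alive for nearly $\log\Delta$ rounds after its top is removed. We build a gadget in which the top survives by luck, so that the ladder stays unspent, and in which the bottom is removed at once if the top falls too early. A vertex adjacent to many copies of this gadget retains a lucky one. Such large branching is normally fatal, but it is harmless while long-lived large cliques from earlier stages are available to block it. About $\sqrt{\log\Delta}$ layers of this selection deliver an unspent ladder at the moment when those cliques run out. We thus trade roughly $\sqrt{\log\Delta}$ scales for roughly $\log\Delta$ further rounds, and we can do so roughly $\sqrt{\log\Delta}$ times.

\subsection{Statement on AI use}

This paper, including its proofs, was produced by an AI system. It has not been checked by a human referee or a proof assistant.

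\section{Preliminaries}

Luby's algorithm is stated as Algorithm~\ref{alg:luby}. Only the order of the priorities matters, so they may come from any continuous distribution. Ties have probability zero.

\begin{algorithm}[h]
\caption{Luby's algorithm}\label{alg:luby}
\begin{algorithmic}[1]
\State $G_0\gets G$
\For{$t=1,2,\dots$}
\State Give each vertex of $G_{t-1}$ an independent uniform priority in $[0,1]$.
\State A vertex \emph{joins} the MIS if its priority is below those of all its neighbors in $G_{t-1}$.
\State Obtain $G_t$ from $G_{t-1}$ by removing the joining vertices and their neighbors.
\EndFor
\end{algorithmic}
\end{algorithm}

A vertex is \emph{alive} until it is removed. We write $N_t(u)$ for the neighborhood of $u$ in $G_t$, which is empty if $u$ has been removed, and $d_t(u)=|N_t(u)|$. Distances are measured in $G$. Throughout, $X=\lfloor\log_2\Delta\rfloor+1$, so that $\Delta<2^X$.

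\begin{definition}[Scales and good vertices]
A vertex of current degree $d\ge1$ has \emph{scale} $\lfloor\log_2d\rfloor\in\{0,\dots,X-1\}$. It is \emph{good} if at least half of its neighbors have scale at most its own, and \emph{bad} otherwise.
\end{definition}

The next lemma is standard~\cite{Luby,MRSZ}.

\begin{lemma}\label{lem:good}
Condition on $G_t$, and let $w$ be good in $G_t$. There is an event $\mathcal E_w$ of probability at least $1/6$ on which $w$ is removed in round $t+1$. It depends only on the priorities within distance $2$ of $w$.
\end{lemma}
\begin{proof}
At least $d_t(w)/2$ neighbors $u$ satisfy $d_t(u)<2d_t(w)$. For each of them, consider the event that $u$ has the smallest priority in $N_t(u)\cup N_t(w)$. These events are disjoint, each has probability at least $1/(3d_t(w))$, and each makes $u$ join. Let $\mathcal E_w$ be their union.
\end{proof}

\section{Counting candidate paths}\label{sec:upper}

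In this section we prove Theorem~\ref{thm:upper} assuming a technical lemma (Lemma~\ref{lem:decay}), which is proved in Section~\ref{sec:decay}.

\paragraph{Setup and notation.}
Weight functions $g$ map $V$ to the nonnegative reals, and $\one_u$ is the indicator of $u$. An \emph{interval} is a set $[i,j]$ of consecutive scales. We write $x_+=\max(x,0)$.

\subsection{Definition of Candidate Weights}

A candidate path takes at most one step at each scale, in increasing order of scale. A step at scale $i$ has weight $2^{2-i}$, which is comparable to the inverse of a degree at that scale. We add one restriction: at scale $i$, a vertex accepts weight only from its $2^{i+1}$ heaviest neighbors.

\begin{definition}[Candidate weight]
For a time $t$ and a scale $i$, let
\[
(S^t_i g)(w)=g(w)+2^{2-i}\max_{\substack{U\subseteq N_t(w)\\ |U|\le 2^{i+1}}}\ \sum_{u\in U}g(u).
\]
For $I=[i,j]$ let $S^t_I=S^t_j\circ\dots\circ S^t_i$, which is the identity if $I$ is empty. The \emph{candidate weight} of $u$ on $I$ is $W_t(u,I)=\|S^t_I\one_u\|_1$.
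\end{definition}

\begin{observation}\label{obs:S}
The following hold.
\begin{enumerate}
\item[(a)] We have $S^t_Ig\ge g$. Moreover, $S^t_Ig$ is nondecreasing in $g$ and nonincreasing in $t$.
\item[(b)] We have $\|S^t_Ig\|_\infty\le 9^X\|g\|_\infty$, and $S^t_Ig$ is supported within distance $X$ of the support of $g$.
\item[(c)] We have $\|S^t_Ig\|_1\le\sum_u g(u)\,W_t(u,I)$.
\item[(d)] We have $\|S^t_ig\|_1\le\sum_u g(u)\bigl(1+2^{2-i}d_t(u)\bigr)$.
\end{enumerate}
\end{observation}
\begin{proof}
Part (a) holds because neighborhoods only shrink. Each $S_i^t$ multiplies the maximum by at most $9$ and extends the support by one step, which gives (b). Each $S^t_i$ is monotone, positively homogeneous, and subadditive, so the same holds for $S^t_I$. This gives (c). For (d), take $U=N_t(w)$, ignoring the restriction on its size.
\end{proof}

Our technical lemma says that the weight on vertices of large degree decays geometrically, up to an additive error with an exponential tail. Let $\Gamma=2\Delta^5\,81^X$.

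\begin{lemma}[Decay]\label{lem:decay}
Condition on $G_t$. Fix a scale $p$, an integer $s\ge0$, and $g\colon V\to[0,9^X]$. Let
\[
Y=\sum_{u:\ d_{t+s}(u)\ge2^p}g(u)
\qquad\text{and}\qquad
y=\Delta\,e^{-s/24}\,\bigl\|S^t_{[p,X-1]}\,g\bigr\|_1 .
\]
Then $\E[Y]\le y$, and $\Pr[Y>y+\Gamma\xi]\le e^{-\xi}$ for every $\xi>0$.
\end{lemma}

\subsection{Definition of Cheap Intervals}

If all degrees are below $2^p$, a step at scale $i$ multiplies the total weight by $O(2^{(p-i)_+})$. We single out the intervals on which these scale ratios have a polynomial product.

\begin{definition}[Cheap interval]
For an integer $0\le p\le X$, the \emph{$p$-cost} of an interval $I$ is $\sum_{i\in I}(p-i)_+$. The interval is \emph{$p$-cheap} if its $p$-cost is at most $X$.
\end{definition}

Single scales, subintervals of $p$-cheap intervals, and the interval $[p,X-1]$ are all $p$-cheap.

\begin{claim}\label{cl:split}
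Let $h=\lfloor\sqrt X\rfloor$ and $p'=(p-h)_+$. Every $p'$-cheap interval is a union of at most seven consecutive $p$-cheap intervals.
\end{claim}
\begin{proof}
Suppose that $I$ is $p'$-cheap and contains $k$ scales below $p'$. Then $k(k+1)/2\le X$, so $I$ contains at most $\sqrt{2X}+h$ scales below $p$. Its $p$-cost is therefore at most $X+h(\sqrt{2X}+h)<4X$. Cut $I$ from left to right into maximal $p$-cheap pieces. Two consecutive pieces have total cost more than $X$, so there are fewer than eight pieces.
\end{proof}

On a cheap interval, only the vertices above the cap can make the candidate weight large.

\begin{lemma}\label{lem:unroll}
Let $I=[i,j]$ be $p$-cheap. For $l\in I$, let $Y_l$ be the total weight that $S^t_{[i,l-1]}\one_u$ places on vertices $w$ with $d_t(w)\ge2^p$. Then
\[
W_t(u,I)\le10^X\Bigl(1+4\Delta\sum_{l\in I}Y_l\Bigr).
\]
\end{lemma}
\begin{proof}
Let $g_l=S^t_{[i,l-1]}\one_u$. Observation~\ref{obs:S}(d) gives
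\[
\|g_{l+1}\|_1\le5\cdot2^{(p-l)_+}\|g_l\|_1+4\Delta Y_l.
\]
The factors $5\cdot2^{(p-l)_+}$ are at least $1$, and their product over $I$ is at most $5^X2^X$. Unrolling the recurrence from $\|g_i\|_1=1$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper} given Lemma~\ref{lem:decay}]
Let $h=\lfloor\sqrt X\rfloor$ and $N=\lceil X/h\rceil$. For $0\le n\le N$, let $p_n=(X-nh)_+$ and $R_n=2X(N-n)$. Set
\[
\xi=\ln\frac{4NX^3\Delta^{R_0}}{\eps},\qquad
Z=10^X(1+8X\Delta\Gamma\xi),\qquad
s=\lceil24\ln(\Delta Z^{14})\rceil .
\]
We divide time into epochs of $s$ rounds and maintain the following invariant.
\begin{quote}
$\mathrm{Inv}(n)$: for every $u$ within distance $R_n$ of $v$ and every $p_n$-cheap interval $I$, we have $W_{ns}(u,I)\le Z$.
\end{quote}
No vertex has degree $2^X$ or more, so Lemma~\ref{lem:unroll} gives $\mathrm{Inv}(0)$.

Now condition on a graph $G_t$, with $t=ns$, that satisfies $\mathrm{Inv}(n)$. Write $p'=p_{n+1}$. By Claim~\ref{cl:split} and Observation~\ref{obs:S}(b,c),
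\begin{equation}\label{eq:seven}
W_t(w,I)\le Z^7\quad\text{for all $p'$-cheap $I$ and all $w$ within distance $R_n-X$ of $v$.}
\end{equation}
Fix a vertex $u$ within distance $R_{n+1}$ of $v$, a $p'$-cheap interval $I=[i,j]$, and $l\in I$. Let $g=S^t_{[i,l-1]}\one_u$. Then $\|g\|_\infty\le9^X$, and $g$ is supported within distance $R_{n+1}+X=R_n-X$ of $v$. Both $[i,l-1]$ and $[p',X-1]$ are $p'$-cheap, so \eqref{eq:seven} and Observation~\ref{obs:S}(c) give
\[
\bigl\|S^t_{[p',X-1]}\,g\bigr\|_1\le Z^7\|g\|_1\le Z^{14}.
\]
Apply Lemma~\ref{lem:decay}, in which $y\le1$ by our choice of $s$. With probability at least $1-e^{-\xi}$, the function $g$ places weight at most $2\Gamma\xi$ on vertices with $d_{t+s}\ge2^{p'}$. By Observation~\ref{obs:S}(a), the same bound then holds for $S^{t+s}_{[i,l-1]}\one_u\le g$.

If this happens for all triples $(u,I,l)$, then Lemma~\ref{lem:unroll} at time $t+s$ gives $\mathrm{Inv}(n+1)$. There are at most $2\Delta^{R_0}X^3$ triples. A union bound over the $N$ epochs shows that $\mathrm{Inv}(N)$ holds with probability at least $1-\eps/2$.

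Since $p_N=0$, the invariant $\mathrm{Inv}(N)$ gives $W_{Ns}(v,[0,X-1])\le Z$. Apply the expectation bound of Lemma~\ref{lem:decay} with $g=\one_v$ and $p=0$. After $\lceil24\ln(2\Delta Z/\eps)\rceil$ further rounds, $v$ has a neighbor with probability at most $\eps/2$. An isolated vertex is decided in the next round.

Finally, let $L=\ln(1/\eps)$. We have $\xi=O(X^{5/2}+L)$, and hence $\ln Z=O(X+\ln(1+L))$. The total number of rounds is
\[
O\bigl(\sqrt X\,(X+\ln(1+L))+L\bigr)=O(X^{3/2}+L).
\]
The last step follows by treating the cases $L\le2^X$ and $L>2^X$ separately.
\end{proof}

\section{Upper bound on the surviving weight}\label{sec:decay}

In this section we prove Lemma~\ref{lem:decay}. The proof is a weighted form of Luby's count of the edges at good vertices.

Let $A_{p-1}=g$, and let $A_i=S^t_iA_{i-1}$ for $p\le i\le X-1$. These functions are determined by $G_t$ and stay fixed for the rest of the proof. They are nondecreasing in $i$ and bounded by $81^X$.

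\begin{definition}[Charges]
Let $t'\ge t$. If $w$ has scale $\ell\ge p$ in $G_{t'}$, its \emph{charge} is
\[
c_{t'}(w)=\frac{g(w)}4+\sum_{u\in N_{t'}(w)}A_{\ell-1}(u).
\]
All other vertices have charge $0$. Let $\Phi_{t'}=\sum_wc_{t'}(w)$.
\end{definition}

Scales and neighborhoods only decrease, so each charge is nonincreasing in time. Also, $Y\le4\Phi_{t+s}$.

\begin{claim}\label{cl:charge}
If $w$ has scale $\ell\ge p$ in $G_{t'}$, then $c_{t'}(w)\le d_{t'}(w)A_\ell(w)/4$. Moreover, the good vertices of $G_{t'}$ carry at least half of $\Phi_{t'}$.
\end{claim}
\begin{proof}
The set $N_{t'}(w)$ is a subset of $N_t(w)$ of size less than $2^{\ell+1}$. By the definition of $S^t_\ell$,
\[
\sum_{u\in N_{t'}(w)}A_{\ell-1}(u)\le2^{\ell-2}\bigl(A_\ell(w)-A_{\ell-1}(w)\bigr).
\]
Also $g(w)/4\le2^{\ell-2}A_{\ell-1}(w)$. Adding these and using $2^\ell\le d_{t'}(w)$ proves the first statement.

Suppose that $w$ is bad. More than half of its neighbors have some scale $\ell'>\ell$, and the charge of each such neighbor contains the term $A_{\ell'-1}(w)\ge A_\ell(w)$. These terms sum to at least $d_{t'}(w)A_\ell(w)/2\ge2c_{t'}(w)$. Different bad vertices use different terms of $\Phi_{t'}$. Hence the bad vertices carry at most $\Phi_{t'}/2$.
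\end{proof}

In particular, every charge is at most $\Delta\,81^X/4$, and $\Phi_t\le\Delta\|A_{X-1}\|_1/4$.

\begin{claim}\label{cl:mgf}
For $0<\theta\le4/\Gamma$ and $t'\ge t$, we have $\E\bigl[e^{\theta\Phi_{t'+1}}\mid G_{t'}\bigr]\le e^{(23/24)\,\theta\,\Phi_{t'}}$.
\end{claim}
\begin{proof}
We use the coloring argument of Janson~\cite{Jan}. Color the vertices with $\chi=2\Delta^4$ colors so that vertices of the same color are at distance at least $5$. Within a color class, the events $\mathcal E_w$ of Lemma~\ref{lem:good} are mutually independent. Write $c(w)=c_{t'}(w)$, and note that $\theta\chi c(w)\le1$. We have
\[
\Phi_{t'+1}\le\Phi_{t'}-\sum_{w\text{ good}}c(w)\one_{\mathcal E_w}.
\]
H\"older's inequality over the color classes, together with $1-e^{-x}\ge x/2$ for $x\in[0,1]$, gives
\[
\E\exp\Bigl(-\theta\sum_{w\text{ good}}c(w)\one_{\mathcal E_w}\Bigr)
\le\prod_{w\text{ good}}\Bigl(1-\frac{1-e^{-\theta\chi c(w)}}6\Bigr)^{1/\chi}
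\le\exp\Bigl(-\frac\theta{12}\sum_{w\text{ good}}c(w)\Bigr).
\]
The last sum is at least $\Phi_{t'}/2$ by Claim~\ref{cl:charge}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Apply Claim~\ref{cl:mgf} $s$ times, starting with $\theta=4/\Gamma$. We obtain
\[
\E\bigl[e^{Y/\Gamma}\bigr]\le\E\bigl[e^{4\Phi_{t+s}/\Gamma}\bigr]\le\exp\bigl(4(23/24)^s\Phi_t/\Gamma\bigr)\le e^{y/\Gamma}.
\]
The two conclusions follow from Jensen's inequality and Markov's inequality.
\end{proof}

\section{Building long-lived vertices}\label{sec:lower}

In this section we prove Theorem~\ref{thm:lower} assuming one more technical lemma (Lemma~\ref{lem:store}), which is proved in Section~\ref{sec:store}.

\paragraph{Setup and notation.}
We work with graphs whose \emph{nodes} have positive integer weights. A node $u$ stands for a clique of $w(u)$ vertices, and adjacent nodes stand for completely joined cliques. All vertices of such a clique are removed in the same round. With exponential priorities, Luby's algorithm therefore takes the following form. In every round, each node $u$ draws an independent exponential \emph{clock} of rate $w(u)$. An alive node joins if its clock is smaller than those of all its alive neighbors. For convenience, removed nodes also draw clocks.

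We assume that $\Delta$ is sufficiently large, and we set
\begin{gather*}
T=X^2,\qquad Q=X^3,\qquad K=Q^7,\qquad H=\lfloor\log_K\Delta\rfloor-2,\\
\tau=\Bigl\lfloor\frac{\sqrt X}{100\log_2X}\Bigr\rfloor,\qquad \mu=\lceil24\,\tau\ln X\rceil,\qquad E=2\mu\tau .
\end{gather*}
Only the first $T$ rounds will matter. We have $H=(1+o(1))X/(21\log_2X)$ and $E\le X/(250\log_2X)$, so $2E+3\le H/2$. We also have $\mu=o(H)$ and $e^{-Q/20}\le K^{-2T}$.

A node of weight $K^h$ has \emph{height} $h$. In all our constructions, each node has weight at most $K^H$, and its neighbors have total weight $O(QK^H)$. The corresponding unweighted graph thus has maximum degree at most $K^{H+2}\le\Delta$.

\subsection{Definition of Gadgets and Fuses}

\begin{definition}[Gadget]
A \emph{gadget} is a weighted graph with a \emph{root} $r$ and a \emph{guard} $g$. The guard is a neighbor of $r$ with $w(g)\ge Kw(r)$, and all other neighbors of $g$ are neighbors of $r$. The height of a gadget is the height of its root. When a gadget is placed in a larger graph, only its root receives new neighbors.
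\end{definition}

\begin{definition}[Muted run and fuses]
The \emph{muted run} of a gadget $F$ is the algorithm on $F$ alone, except that $r$ is never allowed to join. The root still draws clocks and blocks its neighbors. In this run:
\begin{itemize}
\item $\lambda(F)$ is the round in which $r$ is removed, or $\infty$ if there is none.
\item The root \emph{slips} in a round $s\le T$ if it is alive at the start of the round, and its clock is either smaller than those of all its alive neighbors or larger than $Q/w(r)$. We let $\delta(F)$ be the probability that the root ever slips.
\item $F$ \emph{holds until $t$} if $\lambda(F)>t$ and the root never slips.
\end{itemize}
We call $F$ a \emph{$t$-fuse} if it holds until $t$ with probability at least $1/2$.
\end{definition}

The root of a $t$-fuse is alive after $t$ rounds of the actual algorithm with probability at least $1/2$. Our goal is therefore to build a $t$-fuse with large $t$.

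\begin{observation}\label{obs:gadget}
Let $F$ be part of a larger graph that is run with the same clocks. In that run, $r$ or a node outside $F$ may be muted. The following hold during the first $T$ rounds.
\begin{enumerate}
\item[(a)] As long as $r$ is alive, the nodes of $F$ are in the same state as in the muted run of $F$. In particular, $r$ is alive after round $t$ only if $\lambda(F)>t$, and $r$ joins only in a round in which it slips.
\item[(b)] If $F$ holds until $t$ and no outside neighbor of $r$ joins in the first $t$ rounds, then $r$ is alive after round $t$.
\item[(c)] The guard is alive as long as the root is, and $\delta(F)\le2T\,w(r)/w(g)\le2T/K$.
\end{enumerate}
\end{observation}
\begin{proof}
The non-root nodes of $F$ have the same neighbors in both runs, so (a) follows by induction on the round. Part (b) follows from (a). Any join that removes $g$ also removes $r$. Thus a slip requires the clock of $r$ to be below that of $g$ or above $Q/w(r)$. In each round this has probability at most $w(r)/w(g)+e^{-Q}$, which proves (c).
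\end{proof}

\subsection{Gates and Padding}

\begin{definition}[Gate]
Let $F$ be a gadget of height $h$, and let $0\le h'\le h-2$. The gadget $\gate(F,B,h')$ consists of $B$ disjoint copies of $F$, a new root of height $h'$, and a new guard of height $h-1$. The two new nodes are adjacent to each other and to the roots of all the copies. We write $\gate(F,B)$ when $h'=h-2$.
\end{definition}

A gate stays alive for about as long as its longest-lived copy.

\begin{lemma}\label{lem:gate}
Let $F'=\gate(F,B,h')$ and $t\le T$.
\begin{enumerate}
\item[(a)] If $F$ holds until $t$ with probability at least $q$, and $B\delta(F)\le1/10$, then $F'$ holds until $t$ with probability at least $\min(1,Bq)/2$.
\item[(b)] If $B=K^b$, $a\ge0$, and $\Pr[\lambda(F)>s]\le K^{a-s}$ for all $s\le t$, then $\Pr[\lambda(F')>s]\le K^{a+b+2-s}$ for all $s\le t$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) With probability at least $0.9(1-e^{-Bq})\ge0.56\min(1,Bq)$, no copy slips and some copy holds until $t$. Independently, with probability $1-o(1)$, the following is true in each of the first $T$ rounds: the clock of the new guard exceeds $Q/K^h$, and the clock of the new root lies between that of the guard and $Q/K^{h'}$.

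Suppose that both events occur. The new root never slips, and no root of a copy joins. During the first $t$ rounds, the holding copy has an alive root whose clock is at most $Q/K^h$, so the new guard does not join. Hence $F'$ holds until $t$.

(b) Let $\lambda^*$ be the largest value of $\lambda$ among the copies. By Observation~\ref{obs:gadget}(a), all their roots are gone after round $\lambda^*$. In each later round, the new root survives only if its clock is below that of the new guard, which has probability at most $1/K$. Therefore
\[
\Pr[\lambda(F')>s]\le\sum_{i=0}^{s}K^{-i}\Pr[\lambda^*>s-i-1]\le(s+1)K^{a+b+1-s}\le K^{a+b+2-s}.\qedhere
\]
\end{proof}

Gates can boost a small success probability, at a cost in height.

\begin{lemma}\label{lem:boost}
Suppose that $F$ has height $h$ and holds until $t$ with probability at least $K^{-s}$, where $s$ is an integer with $0\le s\le h-5$. Then there is a $t$-fuse of height $h-s-5$.
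\end{lemma}
\begin{proof}
The gadget $F'=\gate(F,1,h-s-3)$ holds until $t$ with probability at least $K^{-s}/2$. By Observation~\ref{obs:gadget}(c), $\delta(F')\le2TK^{-s-2}$. Lemma~\ref{lem:gate}(a) now shows that $\gate(F',K^{s+1})$ is a $t$-fuse.
\end{proof}

This cost can be avoided if a heavier fuse is available to keep the copies from joining.

\begin{lemma}[Padding]\label{lem:pad}
Let $F$ be a gadget of height $h$ with $\Pr[\lambda(F)>t]\le K^{-b}$, where $b\ge0$. Let $P$ be a $t$-fuse of height at least $h+b+1$. Form $F^+$ by joining the root of $F$ to the roots of $Q$ disjoint copies of $P$. Then
\[
\lambda(F^+)\le\lambda(F)\qquad\text{and}\qquad\delta(F^+)\le K^{-b}/10.
\]
Moreover, for every $t'\le T$, the probability that $F^+$ holds until $t'$ is at least half of that for $F$.
\end{lemma}
\begin{proof}
Let $r$ be the common root of $F$ and $F^+$. The first inequality is Observation~\ref{obs:gadget}(a).

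Consider the muted run of $F^+$. While $r$ is alive, no root of a copy of $P$ has joined, so each such root is alive exactly when it is alive in its own muted run. With probability at least $1-2^{-Q}$, some copy has $\lambda>t$. In any round that starts with the root of some copy alive, the clock of $r$ is below those of all such roots with probability at most $K^{-b-1}$. To slip after round $t$, the root $r$ must survive $t$ rounds and then draw a clock below that of its guard, or else draw a clock above $Q/w(r)$. Hence
\[
\delta(F^+)\le Te^{-Q}+2^{-Q}+TK^{-b-1}+K^{-b}\cdot T/K\le K^{-b}/10 .
\]
Finally, $F^+$ holds until $t'$ whenever $F$ does and no copy of $P$ slips. The latter event is independent of the former and has probability at least $1-2QT/K$.
\end{proof}

\subsection{Extending a Fuse}

The next lemma provides a gadget whose survival probability decays like $K^{-s}$ up to time $t$, but which pays very little for $E$ further rounds.

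\begin{lemma}[Stored ladder]\label{lem:store}
Let $0\le h\le H/2$ and $0\le t\le T/2$. Suppose that $P$ is a $t$-fuse of height at least $h+2$ that holds until $t+\tau$ with probability less than $Q^{-2}$. Then there is a gadget $F$ of height $h$ such that
\begin{enumerate}
\item[(a)] $\Pr[\lambda(F)>s]\le K^{2-s}$ for all $s\le t$, and
\item[(b)] $F$ holds until $t+E$ with probability at least $K^{-(t+2\tau+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower} given Lemma~\ref{lem:store}]
Let $h_j=\lfloor H/2\rfloor-2j$. We construct an increasing sequence of indices $j$, starting at $0$ and with gaps at most $2\mu$. For each index $j$ in the sequence we build a $(j\tau)$-fuse $P_j$ whose height lies between $h_j$ and $h_0$. The fuse $P_0$ consists of a root of height $h_0$ and a guard of height $h_0+1$.

Let $j$ be the last index so far, suppose that $h_j\ge4\mu$, and put $t=j\tau$. Note that $t\le T/2$. If $P_j$ holds until $t+\tau$ with probability at least $Q^{-2}$, then Lemma~\ref{lem:gate}(a) lets us take $P_{j+1}=\gate(P_j,Q^2)$. Otherwise we build $P_{j+2\mu}$ as follows.

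\emph{The invariant.} We maintain a gadget $F$ and integers $a\ge0$ and $\sigma\ge t$ such that
\begin{equation}\label{eq:inv}
\Pr[\lambda(F)>s]\le K^{a-s}\ \text{ for all }s\le t,
\qquad
\Pr[F\text{ holds until }t+E]\ge K^{a-\sigma}.
\end{equation}
Initially $F$ is given by Lemma~\ref{lem:store} with $P=P_j$ and $h=h_j-\mu-1$. We take $a=2$ and $\sigma=t+2\tau+3$.

\emph{One layer of selection.} Let $D=t-a$, and suppose that $D\ge\mu$. Put
\[
b=\max\bigl(\mu,\lfloor D/(4\tau)\rfloor\bigr)\le D.
\]
Let $j'$ be the first index in the sequence with $j'\tau\ge a+b$. Then $j'\le j$ and $j'\le(a+b)/\tau+2\mu$. So $P_{j'}$ is an $(a+b)$-fuse of height at least
\[
h_j+\Bigl(\frac{2(D-b)}\tau-4\mu\Bigr)_+\ \ge\ h_j+b-\mu .
\]
The last inequality is clear if $b=\mu$. If $b>\mu$, it follows from $D\ge4\tau b$, which gives $2(D-b)/\tau\ge6b$.

The height of $F$ is at most $h_j-\mu-1$, and $\Pr[\lambda(F)>a+b]\le K^{-b}$. We may therefore apply Lemma~\ref{lem:pad} with $P_{j'}$. We then replace $F$ by $\gate(F^+,K^b)$. By Lemma~\ref{lem:gate}(a), the new gadget holds until $t+E$ with probability at least $K^{a+b-\sigma}/4$. Together with Lemma~\ref{lem:gate}(b), this shows that \eqref{eq:inv} holds with $(a+b+2,\,\sigma+3)$ in place of $(a,\sigma)$. The height has dropped by $2$.

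\emph{Finishing the step.} We repeat this until $D<\mu$. Each layer lowers $D$ by at least $D/(4\tau)$, so the number of layers is
\[
k\le4\tau\ln T+1\le\mu/3+1.
\]
At the end, $F$ has height $h_j-\mu-1-2k$, and $\sigma-a\le\mu+2\tau+3+3k$. Lemma~\ref{lem:boost} gives a $(t+E)$-fuse of height
\[
h_j-2\mu-5k-2\tau-9\ \ge\ h_j-4\mu=h_{j+2\mu}.
\]
Since $t+E=(j+2\mu)\tau$, we may take this fuse as $P_{j+2\mu}$.

The construction continues until $h_j<4\mu$, at which point $j\ge H/5$. The final gadget is a $t$-fuse with $t\ge H\tau/5=\Omega(X^{3/2}/\log^2X)$. We let $v$ be any vertex in the clique of its root.
\end{proof}

\section{Storing a ladder}\label{sec:store}

In this section we prove Lemma~\ref{lem:store}. The gadget $F$ has three parts.
\begin{itemize}
\item \emph{The ladder.} For $0\le i\le E$ there are nodes $u_i$ and $g_i$, of heights $h+2i$ and $h+2i+1$. There is also an \emph{apex} $x=u_{E+1}$ of height $h+2E+3$. For each $0\le i\le E$, the nodes $u_i,g_i,u_{i+1}$ form a triangle. The root is $r=u_0$ and the guard is $g_0$.
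\item \emph{The pendants.} The apex has $Q^2$ pendant paths $x$--$p$--$q$, with $w(p)=w(x)/Q^3$ and $w(q)=w(x)/Q^6$.
\item \emph{The triggers.} For $1\le j\le Q$ there are a \emph{trigger} $z_j$ and a \emph{switch} $y_j$, both of height $h+1$, and a copy $P^{(j)}$ of $P$. The trigger $z_j$ is adjacent to $r$, $x$, and $y_j$. The switch $y_j$ is also adjacent to the root of $P^{(j)}$.
\end{itemize}
If the apex falls early, a trigger joins and removes the root. If the apex outlives the copies of $P$, the switches remove the triggers, and the root then lasts as long as the ladder.

The neighbors of $x$ outside the pendants have total weight at most $2w(x)/K^2$. The following calculation is proved in Appendix~\ref{app:apex}.

\begin{claim}\label{cl:apex}
Consider a round at whose start $x$ is alive.
\begin{enumerate}
\item[(a)] The apex survives the round with probability at most $(1+2/K)/K$.
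\end{enumerate}
Suppose further that at least $Q^2-T$ pendants are alive. Consider only the clocks of $x$ and of the alive pendants.
\begin{enumerate}
\item[(b)] With probability at least $(1-9/Q)/K$, the clock of $x$ is at most $Q/w(x)$, the clocks of one pendant are ordered $q<p<x$, and those of every other pendant are ordered $x<p<q$.
\item[(c)] With probability at least $1/(2Q)$, the clock of $x$ is at most $Q/w(x)$, and the smallest clock belongs to one of the nodes $p$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:store}(a)]
Call $j$ \emph{steady} if $P^{(j)}$ holds until $t$ and, in each of the first $t$ rounds, the clock of its root is below that of $y_j$. These events are independent, and each has probability at least $1/2-T/K\ge0.45$. By Hoeffding's inequality, fewer than $Q/4$ indices are steady with probability at most $e^{-0.08Q}\le K^{-2T}$.

If $j$ is steady, then $y_j$ does not join in the first $t$ rounds, by Observation~\ref{obs:gadget}(b) and induction on the round. While $r$ is alive, $z_j$ can have been removed only by $y_j$ joining. So, except with probability $K^{-2T}$, at least $Q/4$ triggers are alive at the start of every round up to $t$ that starts with $r$ alive.

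Consider a round that starts with $x$ removed, $r$ alive, and at least $Q/4$ triggers alive. Except with probability $2^{-Q/4}$, some alive trigger has a smaller clock than its switch. Take the first such trigger. Conditionally, its clock is exponential with rate $2Kw(r)$, and it joins unless the clock of $r$ is smaller. Thus $r$ survives the round with probability at most $2^{-Q/4}+1/(2K+1)\le1/K$.

We combine this with Claim~\ref{cl:apex}(a) and sum over the round, if any, in which $x$ is removed. For $1\le s\le t$ we obtain
\[
\Pr[\lambda(F)>s]\le K^{-2T}+(s+1)\Bigl(\frac{1+2/K}K\Bigr)^{s-1}\le K^{2-s}.
\]
For $s\le0$ the bound is trivial.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:store}(b)]
Let $t'=t+2\tau$, and note that $t'+E+1\le T$. We prescribe the clocks of the apex and its pendants as follows. In each of the first $t'$ rounds, the event of Claim~\ref{cl:apex}(b) occurs for the pendants not yet used, and the pendant with $q<p<x$ becomes used. In round $t'+1$, the event of Claim~\ref{cl:apex}(c) occurs. This scenario has probability at least
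\[
K^{-t'}(1-9/Q)^{T}\cdot\frac1{2Q}\ \ge\ \frac{K^{-t'}}{4Q}.
\]
The next three events depend only on the other clocks.
\begin{enumerate}
\item[(i)] In each of the first $T$ rounds, the clocks of $u_0,g_0,u_1,\dots,u_E,g_E$ are decreasing in this order. The clocks of $g_E$ and of all triggers exceed $Q/w(x)$, and the clock of $r$ is at most $Q/w(r)$.
\item[(ii)] For every $j$, the root of $P^{(j)}$ never slips and $\lambda(P^{(j)})\le t+\tau$.
\item[(iii)] For every $j$, the clock of $y_j$ is below that of $z_j$ in one of the rounds $t+\tau+1,\dots,t'$.
\end{enumerate}
They fail with probabilities at most
\[
T\Bigl(\frac{2E+1}K+\frac{2Q}{K^2}+e^{-Q}\Bigr),\qquad Q\Bigl(\frac1{Q^2}+\frac{2T}K\Bigr),\qquad Q\,2^{-\tau},
\]
respectively, all of which are $o(1)$. Hence the scenario and all three events occur together with probability at least $K^{-t'}/(8Q)\ge K^{-t'-1}$. We show that $F$ then holds until $t+E$.

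For $i\le E$, the node $g_i$ is alive whenever $u_i$ is. By (i), none of $u_0,\dots,u_E$ joins, and $r$ never slips. In the first $t'+1$ rounds, the apex blocks $g_E$ and all the triggers. It therefore follows the scenario: it loses one pendant in each of the first $t'$ rounds, and in round $t'+1$ it is removed without joining.

By (ii), the root of $P^{(j)}$ is removed by round $t+\tau$ without joining. By (iii), the switch $y_j$ has therefore joined by round $t'$ and removed $z_j$. So no trigger ever joins.

It remains to follow the ladder. By (i) and the scenario, $g_i$ can join only in a round that starts with $u_{i+1}$ removed. Thus $u_i$ can be removed only by $g_i$ joining, and this happens at least one round after the removal of $u_{i+1}$. It follows that $r$ is alive after round $t'+1+E\ge t+E$.
\end{proof}

\appendix
\section{Deferred proofs}
\subsection{The clocks at the apex}\label{app:apex}

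\begin{proof}[Proof of Claim~\ref{cl:apex}]
Rescale the clocks so that $x$ has rate $1$. Each node $p$ then has rate $\beta=Q^{-3}$, and each node $q$ has rate $\gamma=Q^{-6}$. The total rate of the apex and all its pendants is at most $1+2/Q$. While $x$ is alive, the two nodes of a pendant are either both alive or both removed.

(a) For $x$ to survive, some alive neighbor must have a smaller clock and must not join. A neighbor outside the pendants has a smaller clock with probability at most $2/K^2$. A node $p$ with a smaller clock than $x$ fails to join only if its pendant is ordered $q<p<x$. For each pendant, this order has probability at most $\beta\gamma=Q^{-9}$. A union bound over the $Q^2$ pendants gives $1/K+2/K^2$.

(b) Fix an alive pendant. The three smallest clocks are those of its node $q$, its node $p$, and $x$, in this order, with probability at least $\beta\gamma(1+2/Q)^{-3}$. By memorylessness, every other pendant then has $p<q$ with conditional probability at least $1-Q^2\gamma/\beta=1-1/Q$. These events are disjoint for different pendants, and the clock of $x$ exceeds $Q$ with probability $e^{-Q}$. The probability in question is therefore at least
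\[
(Q^2-T)\,Q^{-9}\,(1-6/Q)(1-1/Q)-e^{-Q}\ \ge\ \frac{1-9/Q}K .
\]

(c) The probability is at least $(Q^2-T)\,\beta/(1+2/Q)-e^{-Q}\ge1/(2Q)$.
\end{proof}

\end{document}
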